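# Couplings of three-dimensional Brownian motions with disjoint traces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two independent Brownian paths in $\mathbb R^3$ meet almost surely. We prove that they can be coupled so that, almost surely, no point is visited by both at positive times. This answers the Brownian version of the three-dimensional problem of Benjamini and Kozma. Countably many Brownian motions can be coupled in this way, even if they start from the same point and must remain within $\varepsilon$ of each other forever.

The main step is that any two sets of paths of positive Wiener measure contain a disjoint pair. We derive it from a bound on the overlap of two level-set clusters of the Gaussian free field.

We also show that no co-adapted coupling has disjoint traces, and we extend the construction to families of independent paths.

## 1. Introduction

### 1.1. Disjoint traces

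In [4], Benjamini and Kozma ask whether two simple random walks on $\mathbb Z^d$ can be coupled so that, with positive probability, no site is visited by both. Visits at different times count. This distinguishes the question from those on shy couplings [3] and avoidance couplings [1]. They give a positive answer for $d=4$, using Hall's marriage theorem, and leave $d=3$ open.

For Brownian motion, dimension three is the only case to be decided. If $d\ge4$, independent paths are disjoint [9]. In the plane, one path draws loops around every bounded set, and the other has to cross them. If $d=3$, independent paths meet at every large scale, along a set of dimension one. We show that all these intersections can be removed without changing the law of either path.

**Theorem 1.1.** *Let $x_1,x_2,\dots$ be points of $\mathbb R^3$, not necessarily distinct, and let $\varepsilon>0$. There are processes $B^1,B^2,\dots$ on one probability space, each $B^i$ being a Brownian motion started at $x_i$, such that almost surely, for all $i\neq j$,*

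1. *$B^i_s\ne B^j_t$ for all $s,t>0$;*
2. *$|(B^i_t-x_i)-(B^j_t-x_j)|\le\varepsilon$ for all $t\ge0$.*

**Remark 1.2.** Points are polar, so for distinct starting points the first assertion extends to $s,t\geq 0$. For $s,t>0$ we prove it modulo $\mathbb Z^3$. It therefore also holds on the torus $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, where every trace is dense.

Theorem 1.1 comes from a strong form of Hall's condition. Let $\mathbb W_T$ be the law of Brownian motion on $\mathbb T^3$ during $[0,T]$, with uniform starting point. For two paths, $\operatorname{dist}$ denotes the distance between their traces.

**Theorem 1.3.** *For all $\alpha,T>0$ there is $\delta>0$ with the following property. If $A,A'$ are Borel sets of paths with $\mathbb W_T(A),\mathbb W_T(A')\ge\alpha$, then $\operatorname{dist}(\omega,\omega')\ge\delta$ for some $\omega\in A$ and $\omega'\in A'$.*

### 1.2. Comparison with the lattice case

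Two walks with no common vertex may pass at distance one from each other, and their scaling limits then intersect. Disjointness on the lattice is thus not enough for Theorem 1.3. We need a separation proportional to the size of the walks.

Let $V=(\mathbb Z/N\mathbb Z)^3$. Let $\mathbf P_N$ be the law of the walk on $V$ that starts uniformly, jumps to each neighbour at rate $1$, and is killed at rate $2N^{-2}$.

**Theorem 1.4.** *For every $\alpha>0$ there are $c,\delta>0$ such that, for all large $N$ and all measurable $A,A'$ with $\mathbf P_N(A),\mathbf P_N(A')\ge\alpha$,*
$$\mathbf P_N^{\otimes2}\big(\gamma\in A,\ \gamma'\in A',\ \operatorname{dist}(\gamma,\gamma')\ge\delta N\big)\ge c.$$

Two comments relate this to [4].

- In $\mathbb Z^4$, independent walks meet on a given scale $N$ with probability of order $1/\log N$, and the argument of [4] uses this smallness. In dimension three the probability does not tend to zero.
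- By Theorem 1.1 and Donsker's theorem, two $n$-step walks on $\mathbb Z^3$, started at $0$ and $(\lfloor\sqrt n\rfloor,0,0)$, can be coupled so that their traces are $\delta\sqrt n$ apart with probability at least $1-\eta$. Here $\eta>0$ is arbitrary, $\delta=\delta(\eta)>0$, and $n$ is large. We do not address lattice walks run for infinite time.

### 1.3. A negative result

A coupling is *co-adapted* if both processes are Brownian motions in a common filtration. The couplings of Theorem 1.1 cannot be of this kind.

**Proposition 1.5.** *For every co-adapted coupling $(B,B')$ in $\mathbb R^3$, the sets $B(0,\infty)$ and $B'(0,\infty)$ intersect almost surely.*

Our construction uses a Gaussian free field $\chi$ instead. Take $\theta$ of order $N^{-1/2}$. By an isomorphism theorem, the boundary cluster of $\{\chi>0\}$ contains a Poisson cloud of walks, and so does the boundary cluster of $\{\chi<\theta\}$. We prove that these two clusters overlap next to a bounded number of vertices only. Consequently, a walk can be deleted from the first cloud without changing the second cluster, at the price of prescribing a bounded number of signs. The deleted walk is independent of the second cloud, and it avoids that cloud with probability bounded below.

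The isomorphism is due to Lupu [13], following Le Jan [12] and Sznitman [15]. We use its version with boundary excursions [2]. Drewitz, Prévost and Rodriguez [8] combined it with local sign changes to prove percolation of sign clusters. Controlling the capacity of a cluster through an average of the field is an idea of Lupu and Werner [14] and of Ding and Wirth [7], and Lemma 4.2 is a variant of it. Contacts between clusters at level zero have been studied by Cai and Ding [5, 6]. Their estimates are not used here.

Section 2 introduces the field and states the overlap bound. Section 3 deduces Theorems 1.4, 1.3 and 1.1 from it, and Section 4 proves it. Proposition 1.5 is proved in Section 5. Section 6 treats families of independent paths.

## 2. The free field on a metric torus

### 2.1. The metric graph

Join neighbouring points of $V$ by segments of length $1$, called *edges*. Attach to each $x\in V$ two segments of length $N^2$, called *cables*, with free ends $x^+$ and $x^-$. The word *vertex* is reserved for points of $V$.

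Fix $a>0$ and set
$$\theta=a/\sqrt N .$$
Throughout, $N$ is large in terms of $a$. Let $\chi$ be the Gaussian free field on this metric graph, with boundary value $\theta$ at the ends $x^+$ and $0$ at the ends $x^-$. On $V$ it is Gaussian with mean $\theta/2$ and covariance $(-\Delta+2N^{-2})^{-1}$. It is interpolated on the segments by conditionally independent standard Brownian bridges.

The return probability of the walk on $V$ at time $t$ is at most $C((1+t)^{-3/2}+N^{-3})$. Hence
$$1/8\le\operatorname{Var}\chi_x\le C\qquad(x\in V).$$
In particular the event $\Omega=\{\max_V|\chi|\le\log N\}$ has probability tending to $1$.

We need two consequences of the reflection principle. A bridge of length $l$ from $u>0$ to $v>0$ has no zero with probability
$$1-e^{-2uv/l}\le 2uv/l.\tag{2.1}$$
Call an oriented segment $[x,y]$ *blocked* if, going from $x$ to $y$, the field takes the value $\theta$ and later the value $0$. If $\chi_x\le\theta$ and $\chi_y\ge0$, then, given the end values, a segment of length $l$ is blocked with probability
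$$\exp\big(-2\theta(\chi_y+\theta-\chi_x)/l\big).\tag{2.2}$$

We also use the strong Markov property ([13], [2, Proposition 2.1]), in the following form. On a finite metric graph, reveal a free field on the closure of the components of its positivity set that contain prescribed boundary points. On the remainder of the graph, the field is then a free field with the original boundary values, and with value $0$ at the new boundary points.

### 2.2. Loops and excursions

Let $\mathcal L$ be the Brownian loop soup of intensity $1/2$ on the metric graph. Let $\Xi$ be an independent Poisson process of Brownian excursions between the ends $x^+$, with intensity $\theta^2/2$ times the excursion measure. The normalisations are those of [2, Section 2.2]. Write $\ell=\ell_{\mathcal L}+\ell_\Xi$ for the total local time.

**Theorem 2.1** ([13], [2, Section 2.3]). *The components of $\{\ell>0\}$ are the clusters formed by the loops and excursions. Give the sign $\sigma=+1$ to the clusters containing an excursion, and independent fair signs to the others. Then $\sigma\sqrt{2\ell}$ has the law of $\chi$.*

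From now on $\chi=\sigma\sqrt{2\ell}$. The following facts are part of the construction of these processes; see [12], [13, Section 2] and [2, Section 2.2].

**(F1)** An excursion that visits $V$, parametrised by its local time on $V$, is a walk. These walks form a Poisson process of intensity $\lambda\mathbf P_N$, where
$$\lambda=\tfrac{\theta^2}{2}\cdot N^3\cdot N^{-2}\cdot\tfrac12=a^2/4 .$$
The last factor $1/2$ is the probability of leaving through an end $y^+$.

**(F2)** Consider the discrete skeletons of these walks and of the loops visiting at least two vertices. Let $n_y$ be their total number of visits to $y$. Given the skeletons, the local times of the visits are independent exponential variables of rate $6+2N^{-2}$. The loops visiting no vertex other than $y$ add at $y$ an independent Gamma variable of shape $1/2$ and the same rate. Given all these variables, the law of $\ell$ inside the segments depends only on the skeletons and on the totals $(\ell(y))_{y\in V}$.

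### 2.3. Two clusters

We associate four sets of vertices with $\chi$.

- $V^+$ consists of the vertices joined to an end $x^+$ in $\{\chi>0\}$.
- $V^-$ consists of the vertices joined to an end $x^-$ in $\{\chi<\theta\}$.
- $K$ consists of the vertices joined to an end $x^-$ by a path in $\{\chi<\theta\}$ that contains no vertex of $V^+$.
- $Y$ consists of the $y\in V^+$ for which some segment $[x,y]$, with $x\in K$ or $x=y^-$, is not blocked.

Thus $Y$ records where the second cluster overlaps the first.

The walks of $\Xi$ stay in $V^+$. Replacing $\chi$ by $\theta-\chi$ and exchanging the two cables at each vertex preserves the law of the field and swaps $V^+$ with $V^-$. So $V^-$ can also be coupled with a Poisson process of walks of intensity $\lambda\mathbf P_N$, all of which stay in $V^-$.

**Proposition 2.2.** *For every $a>0$ there is $k<\infty$ such that, for all large $N$, with probability at least $9/10$,*
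$$|Y|\le k\qquad\text{and}\qquad 2\ell_{\mathcal L}(y)>\theta^2\ \text{ for all }y\in Y.\tag{2.3}$$

The proof occupies Section 4.

## 3. Existence of couplings with disjoint traces

### 3.1. Proof of Theorem 1.4

Independent walks that come close to each other are likely to meet. Estimates of this kind go back to Lawler [10]. We prove the form we need at the end of the section.

**Lemma 3.1.** $\displaystyle\lim_{\delta\to0}\limsup_{N\to\infty}\mathbf P_N^{\otimes2}\big(0<\operatorname{dist}(\gamma,\gamma')\le\delta N\big)=0.$

*Proof of Theorem 1.4.* Choose $a$ so that $\lambda\alpha=100$, and take $k$ from Proposition 2.2.

Let $\Xi'$ be a Poisson process of walks staying in $V^-$, as in Subsection 2.3. We sample it from its conditional law given $V^-(\chi)$, independently of everything else. Call a value of $V^-$ *good* if, given this value, $\Xi'$ contains a walk of $A'$ with probability at least $1/2$. Then $V^-$ is good with probability at least $1-2e^{-100}$.

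*Adding an excursion.* Let $\gamma$ be an excursion independent of $(\mathcal L,\Xi,\sigma,\Xi')$, whose law is the normalised intensity of the excursions with walk in $A$. Let $\mathcal A$ be the cluster of $\gamma$ in $(\mathcal L,\Xi+\delta_\gamma)$, and put
$$\chi^\gamma=\sqrt{\chi^2+2\ell_\gamma}\ \text{ on }\mathcal A,\qquad\chi^\gamma=\chi\ \text{ elsewhere}.$$
This is the field that Theorem 2.1 associates with $(\mathcal L,\Xi+\delta_\gamma)$. Note that $\chi^\gamma\ge\chi$ and $\mathcal A\cap V\subset V^+(\chi^\gamma)$.

By the Mecke formula, the law of $\Xi+\delta_\gamma$ has density $\Xi(A)/(\lambda\mathbf P_N(A))$ with respect to that of $\Xi$. This density has variance at most $1/100$, so the two laws are within $1/20$ in total variation. Let $\mathcal E$ be the event that the enlarged configuration satisfies (2.3) and that $V^-(\chi^\gamma)$ is good. It follows that $\mathbb P(\mathcal E)\ge1/2$.

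*Removing it.* Condition on $\mathcal L$, $\Xi$, $\gamma$ and the signs outside $\mathcal A$. This determines $\chi^\gamma$ and $\mathcal E$. The clusters of $(\mathcal L,\Xi)$ inside $\mathcal A$ still have independent signs, each positive with probability at least $1/2$. Hence, on $\mathcal E$, with conditional probability at least $2^{-k}$, we have $\chi_y>0$ for every $y\in Y(\chi^\gamma)$. The loops are the same in both configurations, so (2.3) then gives
$$\chi_y>\theta\qquad\text{for all }y\in Y(\chi^\gamma).\tag{3.1}$$

Assume (3.1), and consider a simple path in $\{\chi<\theta\}$ from an end $z^-$ to a vertex. We claim that it avoids $V^+(\chi^\gamma)$. Otherwise, let $y$ be its first vertex in that set and $[x,y]$ the segment leading to $y$.

Since $\mathcal A$ is connected and contains a vertex, every segment meeting $\mathcal A$ has a vertex in $\mathcal A$. So the path avoids $\mathcal A$ up to $x$, and either $x\in K(\chi^\gamma)$ or $x=y^-$. Moreover $\mathcal A\cap[x,y]$ is empty or is an interval ending at $y$. Before this interval $\chi^\gamma=\chi<\theta$, and on it $\chi^\gamma>0$. Thus $[x,y]$ is not blocked for $\chi^\gamma$. This gives $y\in Y(\chi^\gamma)$ and contradicts (3.1).

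Every such path therefore avoids $\mathcal A$, and $\chi^\gamma=\chi$ along it. Together with $\chi\le\chi^\gamma$, this shows that $V^-(\chi)=V^-(\chi^\gamma)$ and that this set contains no vertex of $\gamma$. We have proved
$$\mathbb P\big(V^-(\chi)\text{ is good and contains no vertex of }\gamma\big)\ge2^{-k-1}.$$

*Conclusion.* With probability at least $2^{-k-2}$, the process $\Xi'$ contains a walk of $A'$ that shares no vertex with $\gamma$. Since $\Xi'$ and $\gamma$ are independent, computing the mean number of such walks gives
$$\mathbf P_N^{\otimes2}\big(\gamma\in A,\ \gamma'\in A',\ \operatorname{dist}(\gamma,\gamma')>0\big)\ge\frac{\alpha\,2^{-k-2}}{\lambda}.$$
The right-hand side depends only on $\alpha$. Lemma 3.1 finishes the proof. $\square$

### 3.2. Proof of Theorems 1.3 and 1.1

*Proof of Theorem 1.3.* Under $\mathbf P_N$, the path $t\mapsto\gamma(N^2t/2)/N$ converges in law to Brownian motion on $\mathbb T^3$, with uniform starting point and killed at rate $1$. Let $\delta_0$ be given by Theorem 1.4 for $e^{-T}\alpha/2$.

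Let $A_N$ be the set of walks whose rescaled path survives beyond $T$ and is, on $[0,T]$, at uniform distance less than $\delta_0/4$ from some element of $A$. Define $A'_N$ in the same way. By the portmanteau theorem, both sets have measure at least $e^{-T}\alpha/2$ for large $N$. They therefore contain two walks at distance at least $\delta_0N$. The corresponding elements of $A$ and $A'$ are at distance at least $\delta_0/2$. $\square$

Fix $0<s<t$. For a path in $\mathbb R^3$ defined on an interval containing $[s,t]$, let $\Phi$ be the projection to $\mathbb T^3$ of its restriction to $[s,t]$, with time shifted to $[0,t-s]$. Two laws are *separated on $[s,t]$* if they are carried by Borel sets $O,O'$ such that $\Phi(\omega)$ and $\Phi(\omega')$ have disjoint traces for all $\omega\in O$ and $\omega'\in O'$.

**Lemma 3.2.** *Let $\nu,\nu'$ be probability measures on paths whose images under $\Phi$ are absolutely continuous with respect to $\mathbb W_{t-s}$. There are countably many weights $p_m>0$ and probability measures $\nu_m,\nu'_m$, separated on $[s,t]$ for each $m$, such that*
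$$\nu=\sum_mp_m\nu_m,\qquad\nu'=\sum_mp_m\nu'_m .$$

*Proof.* Let $\rho\le\nu$ and $\rho'\le\nu'$ be nonzero measures. Call $p>0$ *admissible* for $(\rho,\rho')$ if $p\mu\le\rho$ and $p\mu'\le\rho'$ for some separated probability measures $\mu,\mu'$.

Such a $p$ exists. Indeed, the topological supports of $\Phi_*\rho$ and $\Phi_*\rho'$ have positive $\mathbb W_{t-s}$-measure. By Theorem 1.3 they contain two paths at positive distance. It suffices to restrict $\rho$ and $\rho'$ to the preimages of small balls around these paths.

Starting from $(\nu,\nu')$, subtract such pairs successively, each time with $p_m$ at least half the supremum of the admissible values. The two remainders always have equal masses. If their limits were nonzero, some $p>0$ would be admissible for the limits, hence at every step. Then $p_m\ge p/2$ for all $m$, contradicting $\sum p_m\le1$. $\square$

*Proof of Theorem 1.1.* We draw a sequence of random labels, each with countably many values. For each $i$ we maintain a law $\nu^i$, determined by the labels drawn so far. After round $n$, it is a law on $C([0,n],\mathbb R^3)$, absolutely continuous with respect to Wiener measure from $x_i$. Initially $\nu^i=\delta_{x_i}$. Round $n\ge1$ has two parts.

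1. Partition the space of paths on $[0,1]$ starting at $0$ into countably many Borel cells of uniform diameter at most $\varepsilon2^{-n}$. Draw one cell according to Wiener measure, independently of the earlier labels. Extend every $\nu^i$ to $[0,n]$ by an independent Brownian increment conditioned to lie in this cell.
2. Treat the pairs $i<j\le n$ in turn. Apply Lemma 3.2 to $(\nu^i,\nu^j)$ on $[1/(n+1),n]$. Draw the label $m$ with probability $p_m$, and replace the two laws by the $m$-th pair.

Let $\bar\nu^i$ be the law obtained by continuing a sample of $\nu^i$ with an independent Brownian motion. At every draw, the conditional mean of the new $\bar\nu^i$ is the old one. Hence the joint laws of an initial sequence of labels and of a sample of the corresponding $\bar\nu^i$ are consistent.

Kolmogorov's extension theorem gives a joint law for all the labels and a path $B^i$. The marginal law of $B^i$ is the initial $\bar\nu^i$, which is Wiener measure from $x_i$. Take the $B^i$ conditionally independent given all the labels.

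Given the labels up to any draw, $B^i$ has the law $\bar\nu^i$ obtained at that draw. It therefore lies almost surely in each of the sets selected for it. The second part of the rounds gives the first assertion, modulo $\mathbb Z^3$. The first part gives the second assertion, since $\sum_n\varepsilon2^{-n}=\varepsilon$. $\square$

*Proof of Lemma 3.1.* Prolong both walks beyond their lifetimes. Put $J=\lfloor\frac12\log_4(1/\delta)\rfloor$ and $r_j=4^j\delta N$ for $1\le j\le J$. Choose at most $C\delta^{-3}$ centres $z$ so that any two points at distance at most $\delta N$ lie in some ball $B(z,2\delta N)$. For small $\delta$, all the balls below can be viewed in $\mathbb Z^3$.

After the first visit of $\gamma$ to $B(z,2\delta N)$, let $\Gamma_j$ be its trace between the exit times of $B(z,r_j)$ and $B(z,2r_j)$. For every $\eta>0$ there is $c_\eta>0$ such that, given the past, $\Gamma_j$ has capacity at least $c_\eta r_j$ with probability at least $1-\eta$. Indeed, this piece lasts at least $\tau=c'_\eta r_j^2$ with probability at least $1-\eta/2$. The occupation measure of a walk of duration $\tau$ has mass $\tau$ and mean Green energy at most $C\tau^{3/2}$. The claim follows from Markov's inequality and the variational formula for capacity.

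The probability that the capacity bound fails for at least half of the indices $j$, at some centre, is at most $C\delta^{-3}2^J\eta^{J/2}$. Fix $\eta$ so small that this tends to $0$ with $\delta$, and condition on $\gamma$ outside this event.

Suppose that $\gamma'$ comes within $\delta N$ of the original trace of $\gamma$ during its own lifetime. At the first such time, choose a corresponding centre $z$. If $\Gamma_j$ satisfies the capacity bound, then $\gamma'$ hits it between its exit times of $B(z,r_j)$ and $B(z,4r_j)$ with conditional probability at least $c>0$. This follows from the last-exit decomposition [11, Chapter 6]. So, except with probability $(1-c)^{J/2}$, the walk $\gamma'$ hits some $\Gamma_j$ before leaving $B(z,4r_J)$.

If this is not an intersection of the original walks, one of them ends within $C\sqrt\delta N$ of the other's trace. Its endpoint is uniform and independent of the other walk, whose trace is covered on average by $C/\delta$ balls of radius $\sqrt\delta N$. This last event thus has probability $O(\sqrt\delta)$. $\square$

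## 4. The overlap of the two clusters

Proposition 2.2 rests on an estimate for a cluster grown outside an arbitrary obstacle.

Let $U\subset V$. Form a metric graph from the edges between vertices of $U$, the cables $[x,x^-]$ with $x\in U$, and finitely many further segments, called *stubs*. Each stub has one end in $U$ and one free end. Let $\kappa_x$ be the sum of the inverse lengths of the stubs at $x$. We assume that $\kappa_x$ is at least the number of neighbours of $x$ outside $U$.

Let $\psi$ be the free field on this graph with value $\theta$ at all free ends. Let $K$ be the set of vertices joined to an end $x^-$ in $\{\psi>0\}$. Let $\bar K$ consist of $K$ and its neighbours in $U$, and put $S=\{x\in U:\kappa_x\ge1\}$.

**Lemma 4.1.** *There are $C_a$ and $N_a$, depending only on $a$, such that for $N\ge N_a$,*
$$\mathbb E\sum_{x\in K\cap S}\psi_x\le C_a\sqrt N,\qquad\mathbb E\,|\bar K\cap S|\le C_a\sqrt N\log N .$$

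We first show how the lemma is used.

### 4.1. Proof of Proposition 2.2

In this subsection constants may depend on $a$.

Reveal $\chi$ on the closure of the components of $\{\chi>0\}$ containing the ends $x^+$. By the strong Markov property, $\psi=\theta-\chi$ is then as in Lemma 4.1, with $U=V\setminus V^+$. The stubs are the unexplored parts of the edges from $U$ to $V^+$ and of the cables $[x,x^+]$, $x\in U$. The two definitions of $K$ agree, and every vertex of $U$ adjacent to $V^+$ belongs to $S$.

**Step 1: the field is not small on $Y$.** Put $h=N^{-1/3}$. We show that
$$\mathbb P(\exists\,y\in Y:\ \chi_y\le h)\to0.\tag{4.1}$$

First consider the vertices $y$ with $0<\chi_y\le h$ for which either $[y^-,y]$ is not blocked or $\chi>0$ on $[y,y^+]$. By (2.1) and (2.2), their mean number is at most
$$N^3\cdot Ch\cdot\theta hN^{-2}=O(N^{-1/6}).$$

For the other vertices, define $V^+_y$ and $K_y$ as $V^+$ and $K$, but in the graph from which $y$ and its segments have been deleted. Let $\mathcal F_y$ be generated by the field on that graph. Let $E_y\in\mathcal F_y$ be the event that $y$ has a neighbour in $V^+_y$, that it has a neighbour in $K_y$, and that $|\chi|\le\log N$ at its six neighbours. Let $H_y$ be the event that $0<\chi_y\le h$ and that some edge $[x,y]$ with $\chi_x<\theta$ is not blocked.

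If $y\in V^+$, then $K\subset K_y$. So, on $\Omega$, any $y\in Y$ with $\chi_y\le h$ that has not yet been counted satisfies $E_y\cap H_y$.

Let $Z_y$ be the event that $0<\chi_y<1/\log N$ and that $\chi$ vanishes somewhere on $[y,y^+]$ and on each of the six edges at $y$. Given $\mathcal F_y$, on $E_y$, the variable $\chi_y$ is Gaussian with variance $(6+2N^{-2})^{-1}$ and mean $O(\log N)$. On $[0,1/\log N]$ its density is therefore within constant factors of its value $f$ at $0$. By (2.1) and (2.2), on $E_y$,
$$\mathbb P(H_y\mid\mathcal F_y)\le Cfh\theta\log N,\qquad\mathbb P(Z_y\mid\mathcal F_y)\ge\frac{cf}{\log N}.$$

On $E_y\cap Z_y$ we have $V^+=V^+_y$ and $K\supset K_y$, so $y\in\bar K\cap S$. Lemma 4.1 now gives
$$\sum_y\mathbb P(E_y\cap H_y)\le Ch\theta\log^2N\ \mathbb E|\bar K\cap S|\le Ch\log^3N .$$
This proves (4.1).

Let $\mathcal D=\{V^+\cap V^-=\emptyset\}$. If $\mathcal D$ fails, the first vertex of $V^+$ on a path in $\{\chi<\theta\}$ from an end $x^-$ belongs to $Y$, and the field there is below $\theta\le h$. Hence $\mathbb P(\mathcal D)\to1$. On $\mathcal D$ we have $V^-=K$.

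**Step 2: the size of $Y$.** The signs outside $V^+$ are fair, so $\mathbb E[\chi_y;\,y\in V^+]=\mathbb E\chi_y=\theta/2$. By (2.2), the mean number of $y\in V^+$ for which $[y^-,y]$ is not blocked is at most
$$2\theta N^{-2}\sum_y\mathbb E[\chi_y+\theta;\ y\in V^+]\le3a^2 .$$

For an oriented edge $e=[x,y]$, set
$$\mathcal D_e=\Omega\cap\mathcal D\cap\{x\in V^-,\ y\in V^+\}.$$
Let $\mathcal D'_e$ be the same event, with the clusters computed after deleting the interior of $e$. On $\mathcal D_e$ neither cluster crosses $e$. Also, neither cluster can cross a blocked edge. Thus
$$\mathcal D'_e\cap\{e\text{ blocked}\}\subset\mathcal D_e\subset\mathcal D'_e .$$

Put $q=2\theta(\chi_y+\psi_x)$, which lies in $[0,1]$ on $\mathcal D'_e$. Using (2.2) and $1-e^{-q}\le2qe^{-q}$, we obtain
$$\mathbb P(\mathcal D_e,\ e\text{ not blocked})\le\mathbb E[2qe^{-q};\mathcal D'_e]\le2\,\mathbb E[q;\mathcal D_e].$$
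Drop $\Omega$ from the last expectation and sum over $e$. By the symmetry of Subsection 2.3, the terms $\chi_y$ and $\psi_x$ contribute equally. The sum is therefore at most
$$48\,\theta\ \mathbb E\sum_{x\in K\cap S}\psi_x\le C .$$
Hence $\mathbb E[|Y|;\Omega\cap\mathcal D]\le C$. We can choose $k$ so that $\mathbb P(|Y|>k)\le1/20$ for large $N$.

**Step 3: the contribution of the loops.** By (F2), given the skeletons and $\chi$, the fraction of $\ell(y)$ due to loops visiting no other vertex has law $\mathrm{Beta}(1/2,n_y)$. It equals $1$ if $n_y=0$. For $u<1$, this fraction is at most $u$ with probability at most $2\sqrt{n_yu}$.

By (F2) and Chebyshev's inequality,
$$\mathbb P(n_y\ge\log^2N)\le2\,\mathbb P\big(\chi_y^2\ge\tfrac17\log^2N\big).$$
So $\max_yn_y\le\log^2N$ with probability tending to $1$.

Suppose that this bound holds, that $|Y|\le k$, and that $\chi>h$ on $Y$. The set $Y$ is determined by $\chi$, and $2\ell=\chi^2$. The conditional probability that $2\ell_{\mathcal L}(y)\le\theta^2$ for some $y\in Y$ is then at most $2k(\theta/h)\log N$, which tends to $0$. Together with Steps 1 and 2, this proves the proposition. $\square$

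### 4.2. Proof of Lemma 4.1

Here $c$ and $C$ are absolute constants. For functions on $U$, define
$$Lf(x)=D_xf(x)-\sum_{z\in U,\,z\sim x}f(z),\qquad D_x=\deg_U(x)+\kappa_x+N^{-2}.$$
Then $G=L^{-1}$ is the covariance of $\psi$ on $U$.

The operator $-L$ generates a killed walk $X$, with laws $\mathrm P_x$ and lifetime $\zeta$. By our assumption on $\kappa$, it is obtained by killing the ordinary walk on $V$. In particular $G(x,x)\le C$. Outside $S$ we have $D_x\le8$.

For $A\subset U$, let $h_A(x)=\mathrm P_x(X\text{ hits }A)$. We use the subadditive capacity
$$\operatorname{cap}(A)=\sum_xLh_A(x)=\min\{\langle f,Lf\rangle:\ f\ge1\text{ on }A\}.$$

The quantity to be bounded is
$$M=\sup_{\nu\in\mathcal N}\langle\nu,m\rangle,\qquad m(x)=\mathbb E[\psi_x;\,x\in K],\qquad\mathcal N=\{\nu:\ 0\le\nu\le1,\ G\nu\le1\}.$$
It is finite. For $\nu\in\mathcal N$, the equation $LG\nu=\nu$ gives
$$D_x\,G\nu(x)\le7.\tag{4.2}$$
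For $t\ge1$, the function $\nu_t(x)=t^{-1}\mathrm P_x(\zeta\le t)$ belongs to $\mathcal N$, because $G\nu_t(x)=t^{-1}\mathrm E_x[\zeta\wedge t]$.

Let $\mathcal K$ be the closure of the components of $\{\psi>0\}$ containing an end $x^-$. Let $\mathcal F$ be generated by $\mathcal K$ and the field on it. For $x\notin K$, let $u(x)$ be the probability that Brownian motion on the metric graph, started at $x$, hits $\mathcal K$ before the free end of a stub. Put $u=1$ on $K$. By the strong Markov property,
$$\mathbb E[\psi_x\mid\mathcal F]=\theta(1-u(x))\qquad(x\notin K).\tag{4.3}$$
Since $\mathbb E\psi_x=\theta$, it follows that
$$m=\theta\,\mathbb Eu.\tag{4.4}$$

This identity will bound $m$ in terms of capacity. The next lemma goes in the opposite direction.

**Lemma 4.2.** *Let $\nu\ge0$, $F\subset U$ and $b>0$ be deterministic, with $G\nu\ge b$ on $F$. Then*
$$b^2\,\mathbb E\operatorname{cap}(K\cap F)\le6\,\langle\nu,G\nu\rangle^{1/2}\langle\nu,m\rangle .$$

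*Proof.* The variable $W=\langle\nu,\psi-\theta\rangle$ is centred Gaussian with variance $v^2=\langle\nu,G\nu\rangle$. We may assume $v>0$. Let $H=\mathbb E[W\mid\mathcal F]$. By (4.3), $H\le\sum_{x\in K}\nu(x)\psi_x$. As $\mathbb EH=0$, this gives $\mathbb E|H|\le2\langle\nu,m\rangle$.

Put $A=K\cap F$, and let $G^A$ be the Green function of $X$ killed also on $A$. Given $\mathcal F$, the variable $W-H$ is centred Gaussian with variance at most $\langle\nu,G^A\nu\rangle$.

The functions $G^A\nu$ and $G\nu-G^A\nu$ are orthogonal for the form $\langle\cdot,L\cdot\rangle$, and the second is at least $b$ on $A$. Therefore
$$\langle\nu,G^A\nu\rangle\le v^2-b^2\operatorname{cap}(A).$$
The inequality $\mathbb E|W|\le\mathbb E|H|+\mathbb E|W-H|$ now yields
$$\sqrt{2/\pi}\ v\le2\langle\nu,m\rangle+\sqrt{2/\pi}\,\Big(v-\frac{b^2\,\mathbb E\operatorname{cap}(A)}{2v}\Big).$$
The claim follows, since $2\sqrt{2\pi}\le6$. $\square$

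Write $S_j$ for the set of vertices within graph distance $j$ of $S$ in $U$.

**Step 1: from $M$ to capacity.** Explore the cable $[x^-,x]$ from $x^-$ up to the first zero of $\psi$. Let $s_x$ be the length that remains, with $s_x=0$ if there is no zero. For $x\notin\bar K$, harmonicity on the metric graph gives
$$Lu(x)=N^{-2}u(x)+\frac{1-u(x)}{s_x}\le\frac1{s_x}.$$
Also $Lu(x)\le D_x$. With $\rho(x)=\min(D_x,1/s_x)$, the maximum principle gives
$$u\le G\rho+h_{\bar K}.$$

At distance $s$ from $x$ on the cable, $\psi$ has mean $\theta\le1$ and variance at most $C+s$. By (2.1),
$$\mathbb P(s_x<s)\le C\theta N^{-2}\sqrt{1+s}\qquad(s\le N^2/2).$$
For $\nu\in\mathcal N$, (4.2) then gives
$$\mathbb E\langle\nu,G\rho\rangle\le\sum_x\mathbb E\min(7,1/s_x)=\sum_x\int_{1/7}^\infty\mathbb P(s_x<s)\frac{ds}{s^2}\le CN .$$

From a vertex of $\bar K\setminus S_1$, the walk hits $K\setminus S$ with probability at least $1/8$. Hence
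$$h_{\bar K}\le\sum_{x\in\bar K\cap S_1}h_{\{x\}}+8h_{K\setminus S}.$$
Now $\langle\nu,h_A\rangle=\langle G\nu,Lh_A\rangle$ is at most $\operatorname{cap}(A)$. By (4.2), it is also at most $7$ when $A$ is a single vertex. From (4.4) we obtain
$$M\le C\theta N+7\theta\,\mathbb E|\bar K\cap S_1|+8\theta\,\mathbb E\operatorname{cap}(K\setminus S).\tag{4.5}$$

**Step 2: vertices close to $S$.** For $x\in S_3$ we have $\mathrm P_x(\zeta\le1)\ge c$: the walk can follow a shortest path to $S$ and be killed there. Therefore
$$\sum_{x\in S_3}m(x)\le C\langle\nu_1,m\rangle\le CM.\tag{4.6}$$

If $x\in K$, then either $\psi>0$ on $[x^-,x]$, or $\psi>0$ on an edge $[z,x]$ whose end $z$ belongs to $K$ without the use of that edge. By (2.1) and the Gaussian tail of $\psi_x$,
$$\mathbb P(x\in K)\le C\theta N^{-2}+2\sum_{z\sim x}\mathbb E[\psi_x^+\psi_z;\,z\in K]\le C\theta N^{-2}+2\log N\sum_{z\sim x}m(z),$$
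where $\psi_x^+=\max(\psi_x,0)$. Since $|\bar K\cap S_1|\le7|K\cap S_2|$, summing over $x\in S_2$ gives
$$\mathbb E|\bar K\cap S_1|\le C\theta N+CM\log N.\tag{4.7}$$

**Step 3: intermediate lifetimes.** Fix a small $\beta>0$. Let $t$ range over $2,4,8,\dots,t_*$, where $t_*$ is the largest power of two not exceeding $\beta N^2$. Put
$$w_t=(t/N^2)^{1/24},\qquad F_t=\{x\in U:\ \mathrm P_x(t/2<\zeta\le t)\ge w_t\},\qquad r=\big\lceil\sqrt{12t/w_t}\,\big\rceil .$$
For small $\beta$ we have $r\le N$. Partition $V$ into boxes $Q$ with sides between $r$ and $2r$. Let $Q^*$ be the set of vertices of $U$ within sup-distance $r$ of $Q$. The sets $Q^*$ have bounded overlap.

By Kolmogorov's maximal inequality, a walk started in $Q$ jumps out of $Q^*$ before time $t\wedge\zeta$ with probability at most $6t/r^2\le w_t/2$. Take $\nu=\nu_t\mathbf 1_{Q^*}$. For $x\in F_t\cap Q$,
$$G\nu(x)=\frac1t\,\mathrm E_x\int_0^\zeta\mathbf 1\{X_s\in Q^*,\ \zeta\le s+t\}\,ds\ge\frac{w_t}4 .$$
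Moreover $G\nu\le1$, so
$$\langle\nu,G\nu\rangle\le Cr^3/t\le Ct^{1/2}w_t^{-3/2}.$$

Apply Lemma 4.2 to each $F_t\cap Q$, and sum over the boxes:
$$\mathbb E\operatorname{cap}(K\cap F_t)\le Ct^{1/4}w_t^{-3}\langle\nu_t,m\rangle\le C\sqrt N\,(t/N^2)^{1/8}M.\tag{4.8}$$
The sum of these bounds over $t$ is at most $C\beta^{1/8}\sqrt N\,M$.

**Step 4: long lifetimes.** Let $R$ be the set of vertices of $U$ that lie neither in $S$ nor in any $F_t$. For $x\in R$ and small $\beta$,
$$\mathrm P_x(\zeta>t_*)\ge e^{-8}-\sum_tw_t\ge e^{-9}.$$
The left-hand side is $f(x)$, where $f=e^{-t_*L}\mathbf 1$. By the spectral theorem, $\langle f,Lf\rangle\le N^3/t_*$. Hence
$$\operatorname{cap}(R)\le CN/\beta.\tag{4.9}$$

Inserting (4.7), (4.8) and (4.9) into (4.5), and recalling that $\theta\sqrt N=a$, we find
$$M\le\frac{Ca}{\beta}\sqrt N+C\big(\theta\log N+a\beta^{1/8}\big)M .$$
Choose $\beta$ small in terms of $a$, and then $N$ large, so that the coefficient of $M$ on the right is at most $1/2$. Then $M\le C_a\sqrt N$. The two assertions of Lemma 4.1 follow from (4.6) and (4.7). $\square$

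## 5. Co-adapted couplings

*Proof of Proposition 1.5.* Let $(\mathcal F_t)$ be the common filtration and $E$ the event that the two traces are disjoint. Let $\operatorname{Cap}$ be the capacity in $\mathbb R^3$ for the kernel $1/|x-y|$. Given $\mathcal F_t$, the future of $B$ is a Brownian motion from $B_t$. Therefore
$$\mathbb P(E^c\mid\mathcal F_t)\ge H_t:=\frac{\operatorname{Cap}(B'[t/2,t])}{\max_{t/2\le s\le t}|B_t-B'_s|}.$$

The numerator divided by $\sqrt t$ has a fixed law. It is almost surely positive, because the occupation measure has finite energy. The denominator divided by $\sqrt t$ is tight for $t\ge1$, whatever the coupling. Hence $\sup_{t\ge1}\mathbb P(H_t<c)\to0$ as $c\to0$.

By Lévy's zero–one law, $H_n\to0$ almost surely on $E$. So $\mathbb P(E)\le\sup_{t\geq 1}\mathbb P(H_t<c)$ for every $c>0$, and $\mathbb P(E)=0$. $\square$

## 6. Generalisation to families of independent paths

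If the paths are not required to stay close, the construction can preserve independence within prescribed families. It also allows drifts to which Girsanov's theorem applies.

**Theorem 6.1.** *For $i\geq 1$, let $\mathbb Q_i$ be a law on $C([0,\infty),\mathbb R^3)$ whose restriction to every interval $[0,n]$ is absolutely continuous with respect to Wiener measure from a point $x_i$. Partition the indices into classes. There are processes $B^i$ of laws $\mathbb Q_i$ such that the processes within each class are independent and, almost surely,*
$$B^i(0,\infty)\cap B^j(0,\infty)=\emptyset$$
*whenever $i$ and $j$ lie in different classes.*

*Proof.* Start with $\nu^i=\mathbb Q_i$. Perform only the second part of each round in the proof of Theorem 1.1, and only for pairs in different classes. Lemma 3.2 applies at every draw, since $\nu^i\ll\mathbb Q_i$.

For a class $I$, each draw changes at most one factor of $\bigotimes_{i\in I}\nu^i$ and preserves the conditional mean of that factor. So the conditional mean of the product is also preserved. Kolmogorov's extension theorem couples the labels with a family $(B^i)_{i\in I}$ of law $\bigotimes_{i\in I}\mathbb Q_i$. Take the classes conditionally independent given the labels. Disjointness follows as in Theorem 1.1. $\square$

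## References

[1] O. Angel, A. E. Holroyd, J. Martin, D. B. Wilson and P. Winkler. Avoidance coupling. *Electron. Commun. Probab.* 18, 2013.

[2] J. Aru, T. Lupu and A. Sepúlveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. *Comm. Math. Phys.* 375, 2020.

[3] I. Benjamini, K. Burdzy and Z.-Q. Chen. Shy couplings. *Probab. Theory Related Fields* 137, 2007.

[4] I. Benjamini and G. Kozma. Coupled but distant. arXiv:2412.16600.

[5] Z. Cai and J. Ding. Heterochromatic two-arm probabilities for metric graph Gaussian free fields. arXiv:2510.20492.

[6] Z. Cai and J. Ding. Separation and cut edge in macroscopic clusters for metric graph Gaussian free fields. arXiv:2510.20516.

[7] J. Ding and M. Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. *Ann. Probab.* 48, 2020.

[8] A. Drewitz, A. Prévost and P.-F. Rodriguez. The sign clusters of the massless Gaussian free field percolate on $\mathbb Z^d$, $d\ge3$ (and more). *Comm. Math. Phys.* 362, 2018.

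[9] A. Dvoretzky, P. Erdős and S. Kakutani. Double points of paths of Brownian motion in $n$-space. *Acta Sci. Math. (Szeged)* 12, 1950.

[10] G. F. Lawler. Cut times for simple random walk. *Electron. J. Probab.* 1, 1996.

[11] G. F. Lawler and V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[12] Y. Le Jan. *Markov Paths, Loops and Fields.* Lecture Notes in Mathematics 2026, Springer, 2011.

[13] T. Lupu. From loop clusters and random interlacements to the free field. *Ann. Probab.* 44, 2016.

[14] T. Lupu and W. Werner. The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. *Probab. Theory Related Fields* 171, 2018.

[15] A.-S. Sznitman. An isomorphism theorem for random interlacements. *Electron. Commun. Probab.* 17, 2012.
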